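\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cW}{\mathcal W}\newcommand{\cU}{\mathcal U}
\newcommand{\Sloc}{\Sigma_{\rm loc}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Hatano--Nelson transition in arbitrary dimension]{The Hatano--Nelson transition in arbitrary dimension and a characterization of the region of localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
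We consider the Anderson model on the $d$-dimensional discrete torus, $d\ge2$, in an imaginary gauge field $g$ directed along an axis. We prove that its eigenvalue distribution has a deterministic limit, given by a Thouless formula, and that the non-real part of this limit begins exactly where the decay rate of the self-adjoint Green function equals $g$. Using a converse to the multiscale analysis, we conclude that arbitrarily weak fields move a positive fraction of the eigenvalues near an energy $E$ off the real axis if and only if $E$ lies outside the region of complete localization. The results hold at every disorder.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1996 Hatano and Nelson \cite{HN1,HN2} proposed a test for localization. Multiply the hopping amplitudes of the Anderson model on a torus by $e^{g}$ in one direction and by $e^{-g}$ in the opposite one. Locally this is a similarity transformation, so an eigenfunction that decays faster than $e^{-g|x|}$ should not notice it. They predicted that eigenvalues remain real until $g$ reaches the inverse localization length, and then become complex. In particular, the response to a very weak field should tell an insulator from a metal.

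In one dimension this picture was established by Goldsheid and Khoruzhenko \cite{GoK1,GoK2}; see also \cite{BSB,GoS}. The non-real eigenvalues accumulate on the curve where the Lyapunov exponent equals $g$. For bars of fixed cross-section, Molinari \cite{Mo} expressed the phase average of the logarithm of the characteristic polynomial through the exponents of the transfer matrix. When all sides of the torus grow, the transition has been studied numerically (e.g., \cite{HN2,KT}). To our knowledge, neither the existence of a limiting eigenvalue distribution nor the location of the transition has been proved for any $d\ge 2$.

In this paper we settle both questions, and show that the test of Hatano and Nelson singles out exactly the region of complete localization. We also prove that the Lyapunov spectrum of a bar, at non-real energies, has a limit as the cross-section grows. Such a limit was observed numerically at real energies in \cite{PA}.

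The characterization rests on an idea of Germinet and Klein \cite{GK2}, extended to several particles by Klein, Nguyen and Rojas-Molina \cite{KNR}: slow spreading up to time $1/\eta$, expressed by the Green function at $E+i\eta$, yields the initial estimate of the multiscale analysis at the real energy $E$. In \cite{KNR} the finite volumes are adapted to the pseudo-distance in which the spreading is slow. We do the same with the random pseudo-distance $-\log|G(x,y)|$, whose balls serve as certificates for the decay of $G$.

To use this idea we must extract decay of $G$ from the eigenvalue distribution, and here higher dimensions present a new difficulty. The torus has $L^{d-1}$ transmission channels, so a single slowly decaying channel is invisible in the limit. We have to show that one slow channel forces a positive density of them, although the relevant determinants are sums of exponentially many terms that may cancel. We do this by inserting perforated walls, which separate the channels, and then removing all walls at once by analytic continuation in one complex parameter.

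Several tools come from elsewhere. Treating $-\log |G|$ as a passage time is familiar below the spectrum \cite{Ze}. From first-passage percolation we borrow superconvolutivity \cite{Ha} and the arguments of Kesten and Alexander for rates of convergence \cite{Ke,Al}. Logarithmic potentials in the values of the random potential were used for strips in \cite{BGV}.

Section~\ref{S:main} contains the statements. In Section~\ref{S:conv} we prove the converse to the multiscale analysis that we need. Section~\ref{S:limit} constructs the limiting distribution, and Section~\ref{S:thr} locates the transition and completes the characterization. The appendices collect estimates on random polynomials and on the Green function.

\section{Main definitions and results}\label{S:main}

\begin{definition}
Let $d\ge2$, and let $\{V_x\}_{x\in\Z^d}$ be independent random variables with a common bounded, compactly supported density $\rho$. The Anderson model is $H=\Delta+V$ on $\ell^2(\Z^d)$, where $(\Delta\psi)(x)=\sum_{|y-x|_1=1}\psi(y)$. For $g\ge0$, the Hatano--Nelson operator acts on the torus $\{0,\dots,L-1\}^d$ by
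\[
(H_{g,L}\psi)(x)=e^{g}\psi(x+e_1)+e^{-g}\psi(x-e_1)+\sum_{j=2}^d\big(\psi(x+e_j)+\psi(x-e_j)\big)+V_x\psi(x).
\]
Its normalized eigenvalue counting measure is denoted by $\mu_{g,L}$.
\end{definition}

We use the following notation.
\begin{enumerate}[(i)]
\item $|x|$ is the maximum norm, $B_r(x)=\{y\in\Z^d:|y-x|\le r\}$, and $B_r=B_r(0)$.
\item $H_\Lambda$ is the restriction of $H$ to $\Lambda\subset\Z^d$, and $G_\Lambda(x,y;z)$ is the kernel of $(H_\Lambda-z)^{-1}$. It is symmetric in $x,y$. We omit $\Lambda=\Z^d$, and often $z$. We write $\eta=|\operatorname{Im}z|$, and $\mu_0$ for the density of states measure of $H$.
\item We set
\[
T_\Lambda(x,y)=\log_+\frac1{|G_\Lambda(x,y)|},\qquad \Theta_\Lambda(x,y,w)=\log_+\frac{|G_\Lambda(x,y)G_\Lambda(y,w)|}{|G_\Lambda(x,w)|},
\]
so that
\begin{equation}\label{tri}
T_\Lambda(x,w)\le T_\Lambda(x,y)+T_\Lambda(y,w)+\Theta_\Lambda(x,y,w).
\end{equation}
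\item For a matrix $A$ with singular values $s_1\ge s_2\ge\dots$ we have $\|\wedge^kA\|=s_1\cdots s_k$. We put $\Phi(A)=\sum_j\log_+s_j=\max_{k\ge0}\log\|\wedge^kA\|$. The submatrix with rows $X$ and columns $Y$ is $A[X,Y]$.
\item Let $Q=\{1,\dots,M\}^{d-1}$ and $q=|Q|$. The \emph{transmission matrix} of the bar $\Lambda_n=\{1,\dots,n\}\times Q$ is
\[
t_n(x,y)=G_{\Lambda_n}\big((1,x),(n,y)\big),\qquad x,y\in Q.
\]
\end{enumerate}

The inverse localization length at a non-real energy is given by the next proposition, proved in Appendix~\ref{A:G}.

\begin{proposition}\label{P:gamma}
For $z\in\C\setminus\R$ the limit
\[
\gamma(z)=-\lim_{n\to\infty}\tfrac1n\,\E\log|G(0,ne_1;z)|
\]
exists and lies in $(0,\infty)$. Moreover $\E\,T(0,x)\ge\gamma(z)|x|-C$ for all $x$, with $C$ independent of $z$.
\end{proposition}

\begin{definition}
The region of complete localization $\Sloc$ is the set of $E\in\R$ for which there are $s\in(0,1)$ and $c,C>0$ such that $\E|G(0,x;z)|^s\le Ce^{-c|x|}$ for all $x$ and all non-real $z$ near $E$.
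\end{definition}

This is the region where the multiscale analysis applies, and also the region of strong dynamical localization \cite{ASFH,GK2,GK3}. By Jensen's inequality, $\gamma$ is bounded below near each point of $\Sloc$. We will need the converse.

\begin{theorem}\label{T:conv}
If $\limsup_{\eta\downarrow0}\gamma(E+i\eta)>0$, then $E\in\Sloc$.
\end{theorem}

For non-real $z$ the limits $\kappa_k=\lim_n\frac1n\E\log\|\wedge^kt_n\|$ exist (Lemma~\ref{L:bar}). The numbers $\lambda_j=\kappa_{j-1}-\kappa_j$ satisfy $0\le\lambda_1\le\dots\le\lambda_q$; they are the nonnegative Lyapunov exponents of the bar. Let $\nu_{z,M}=q^{-1}\sum_j\delta_{\lambda_j}$.

\begin{theorem}[Thouless formula]\label{T:limit}
For $z\in\C\setminus\R$, the measures $\nu_{z,M}$ converge weakly to a measure $\nu_z$ as $M\to\infty$. For every $g\ge0$, almost surely, $\mu_{g,L}$ converges weakly to a deterministic measure $\mu_g$ as $L\to\infty$. The potential $p_g(z)=\int\log|w-z|\,d\mu_g(w)$ is continuous on $\C$, and
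\begin{equation}\label{thouless}
p_g(z)=\int\max\{\lambda,g\}\,d\nu_z(\lambda)\qquad\text{for }z\in\C\setminus\R.
\end{equation}
\end{theorem}

\begin{theorem}[Location of the transition]\label{T:thr}
For $z\in\C\setminus\R$ we have $\min\supp\nu_z=\gamma(z)$. Equivalently, $p_g(z)>p_0(z)$ if and only if $g>\gamma(z)$.
\end{theorem}

\begin{corollary}\label{C:curve}
The set $\cU_g=\{z\in\C\setminus\R:\gamma(z)<g\}$ is open and bounded. We have $\mu_g=\mu_0$ on $\C\setminus\overline{\cU_g}$, and $\partial\cU_g\setminus\R\subset\supp\mu_g$. With $g_c=\inf_z\gamma(z)$,
\[
\mu_g=\mu_0\ \text{ for }g\le g_c,\qquad \mu_g(\C\setminus\R)>0\ \text{ for }g>g_c .
\]
\end{corollary}

Together with Theorem~\ref{T:conv}, these results give the characterization.

\begin{theorem}\label{T:char}
For $E\in\R$ the following are equivalent.
\begin{enumerate}[(i)]
\item $E\in\Sloc$.
\item There is an open disc $U$ centered at $E$ such that $\mu_g=\mu_0$ on $U$ for all small $g$.
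\item There is an open disc $U$ centered at $E$ such that $\mu_g(U\setminus\R)=0$ for arbitrarily small $g>0$.
\end{enumerate}
Moreover, $g_c>0$ if and only if $\Sloc=\R$.
\end{theorem}

Thus, if $E\notin\Sloc$ and $U$ is any disc centered at $E$, then for each small $g>0$, almost surely, a positive fraction of the eigenvalues of $H_{g,L}$ lies in $U\setminus\R$ as $L\to\infty$.

\begin{remark}
At large disorder $\Sloc=\R$ by \cite{AM}, so $0<g_c<\infty$. The recent preprint \cite{OAI} obtains absolutely continuous spectrum for $d\ge3$ and weak uniform disorder; in that case Theorem~\ref{T:char} gives $g_c=0$. That preprint is not used in our proofs.
\end{remark}

\begin{remark}
Our statements concern the limiting distribution, and say nothing about $o(L^d)$ exceptional eigenvalues. We do not treat fields in directions other than the axes.
\end{remark}

\section{Proof of Theorem \ref{T:conv}}\label{S:conv}

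In this section $z=E+i\eta$ with $\eta$ small, $R=1/\eta$, and constants do not depend on $\eta$. Our goal is the hypothesis of the following known result, which combines the bootstrap multiscale analysis \cite[Theorem~3.4]{GK1} with \cite[Section~4]{ASFH}.

\begin{theorem}\label{T:msa}
Suppose that for every $\theta>0$ the probability that $E\notin\sigma(H_{B_{3m}})$ and
\[
|G_{B_{3m}}(x,y;E)|\le m^{-\theta}\quad\text{for all }x\in B_m,\ y\in B_{3m}\setminus B_{3m-3}
\]
has upper limit $1$ as $m\to\infty$. Then $E\in\Sloc$.
\end{theorem}

We also use Reimer's inequality \cite{Re}, in the functional form of \cite{GR}. Let $S$ range over the subsets of a finite set, and let $X_S,Y_S\ge0$ be lower semicontinuous functions of $V|_S$. Then
\begin{equation}\label{reimer}
\E\max_{S\cap S'=\emptyset}X_SY_{S'}\le\E\max_SX_S\ \E\max_SY_S .
\end{equation}
(Apply Reimer's inequality to the level sets, approximated from inside by unions of dyadic cubes, and integrate over the two levels.)

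Let $f(x)=\|T(0,x)\|_{L^2(\P)}$ and $\sigma(x)^2=\Var T(0,x)$. The next lemma shows that fluctuations of $T$ make $f$ grow sublinearly.

\begin{lemma}\label{L:double}
If $0<|x|\le R$, then $f(2x)\le\big(4f(x)^2-2\sigma(x)^2\big)^{1/2}+C\log R$.
\end{lemma}

\begin{proof}
Let $B=B_{R^4}$. For $S\subset B\setminus\{x\}$ and $p\in\{0,2x\}$ put
\[
F_S(p)=\inf\big\{\|(H-z)\varphi-\delta_p\|_\infty:\ \supp\varphi\subset S\big\}\le1 .
\]
This is an upper semicontinuous function of $V|_S$. Since $\varphi(x)=0$, applying $G$ and using \eqref{CT} gives $|G(x,p)|\le CR^{d+1}F_S(p)$. Hence $X_S=-\log F_S(0)$ and $Y_S=-\log F_S(2x)$ satisfy
\[
0\le X_S\le T(0,x)+C\log R,\qquad0\le Y_S\le T(x,2x)+C\log R .
\]
Let $Z=\max_{S\cap S'=\emptyset}(X_S+Y_{S'})$. Expanding the square and using \eqref{reimer}, we see that $\E Z^2$ is at most the second moment of a sum of independent copies of $\max X_S$ and $\max Y_S$. Therefore
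\begin{equation}\label{Z}
\|Z\|_2\le\big(4f(x)^2-2\sigma(x)^2\big)^{1/2}+C\log R .
\end{equation}

Let $\ell=(4d+4)\log R$. Consider the event that $T(0,x),T(x,2x)\le R^2$ and $\Theta(0,u,2x)\le\ell$ for all $u\in B$. By Lemmas~\ref{L:tri} and~\ref{L:lip}, its complement has probability at most $CR^{-4}$, and so contributes at most $C$ to $f(2x)$. On this event set $\tau=|G(0,x)|$, $\tau'=e^{\ell}|G(0,2x)|/\tau$, and
\[
S=\{u\in B:|G(u,0)|>\tau\},\qquad S'=\{u\in B:|G(u,2x)|>\tau'\}.
\]
The bound on $\Theta$ shows that $S\cap S'=\emptyset$ and $\tau'\ge|G(x,2x)|$. In particular neither set contains $x$, and $\tau,\tau'\ge e^{-R^2}$. By \eqref{CT}, $|G(u,0)|$ and $|G(u,2x)|$ are at most $e^{-R^2}$ for $u\notin B$. Taking $\varphi=1_SG\delta_0$ we get $F_S(0)\le C\tau$, and likewise $F_{S'}(2x)\le C\tau'$. Thus $T(0,2x)\le Z+\ell+C$, and the lemma follows from \eqref{Z}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:conv}]
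Let $\eta\downarrow0$ along a sequence on which $\gamma(z)\ge g_0>0$. Fix large integers $J$ and $I$.

\emph{Choice of a scale.} Put $\ell_i=2^i\lceil\log^2R\rceil$. For $v\in\Z^d$ with $2J\le|v|\le4J$, let $f_i=f(\ell_iv)/\ell_i$ and $\sigma_i=\sigma(\ell_iv)/\ell_i$. Lemma~\ref{L:lip} gives $f_i\le CJ$, and Lemma~\ref{L:double} gives
\[
\tfrac12\sigma_i^2\le f_i^2-f_{i+1}^2+CJ/\log R\qquad(0\le i<I).
\]
Hence $\sum_{i<I}\sigma_i^2\le CJ^2$ for small $\eta$. Summing over $v$, we find $\ell=\ell_i$ with $i<I$ such that, with $m=J\ell$,
\begin{equation}\label{var}
\sum_{2J\le|v|\le4J}\sigma(\ell v)^2\le CJ^dm^2/I .
\end{equation}

\emph{Slow spreading.} Consider three events:
\begin{enumerate}[(a)]
\item $T(a,a')\ge g_0m$ for all $a,a'\in\ell\Z^d$ with $|a|\le m$ and $|a'|=3m$;
\item $T(a,x)\le g_0m/8$ for all $a\in\ell\Z^d\cap B_{3m}$ and $x\in B_\ell(a)$;
\item $\Theta\le g_0m/8$ for all triples in $B_{3m+1}$.
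\end{enumerate}
In (a) we have $\E T(a,a')\ge2g_0m-C$ by Proposition~\ref{P:gamma}. By \eqref{var} and Chebyshev's inequality, (a) fails with probability at most $CJ^{2d}/(g_0^2I)$. By \eqref{chain}, (b) fails with probability at most $CJ^d(g_0J)^{-4d}$. By Lemma~\ref{L:tri}, (c) fails with probability $o(1)$ as $\eta\downarrow0$. Choosing $J$, then $I$, then $\eta$, we make the sum of these probabilities as small as we wish. On the three events, two applications of \eqref{tri} give
\begin{equation}\label{slow}
|G(x,y;z)|\le e^{-g_0m/2}\qquad\text{for }x\in B_m,\ 3m-2\le|y|\le3m+1 .
\end{equation}

\emph{Passage to the real energy.} This step follows \cite[Lemma~6.4]{GK2} and \cite{KNR}. Let $\Lambda=B_{3m}$. By the Wegner estimate, $\|G_\Lambda(z)\|\le\|G_\Lambda(E)\|\le m^{d+1}$ with probability at least $1-C/m$. The geometric resolvent identity, the first resolvent identity and \eqref{slow} then give
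\[
|G_\Lambda(x,y;E)|\le Cm^{2d}e^{-g_0m/2}+\eta\,m^{2d+2}
\]
for $x\in B_m$ and $y\in B_{3m}\setminus B_{3m-3}$. Since $m$ is comparable to $\log^2(1/\eta)$, the right side is eventually smaller than any power of $1/m$. Theorem~\ref{T:msa} applies.
\end{proof}

\section{The limiting eigenvalue distribution}\label{S:limit}

From now on $z$ is fixed, and by conjugation we may assume $\operatorname{Im}z=\eta>0$. Constants may depend on $z$ and $g$, but not on $n,k,M,L$.

\subsection{Preliminaries}

Let $\cW\subset\Lambda$ and $K=G_\Lambda[\cW,\cW]$. The Schur complement formula shows that
\begin{equation}\label{schur}
\|K\|,\ \|K^{-1}\|\le C,\qquad\det(H_{\Lambda\setminus\cW}-z)=\det(H_\Lambda-z)\det K,
\end{equation}
the last identity for finite $\Lambda$. So deleting $r$ sites changes $\log|\det(H_\Lambda-z)|$ by at most $Cr$. We write $D_n=\det(H_{\Lambda_n}-z)$.

Divide $\Lambda_n$ into $J$ blocks of lengths $n_j$, separated by single layers that we call walls, so that $n=\sum n_j+J-1$. Taking Schur complements on the walls from left to right, we obtain
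\begin{equation}\label{fact}
t_n=\pm\,t^{(1)}K_1t^{(2)}\cdots K_{J-1}t^{(J)} .
\end{equation}
Here the $t^{(j)}$ are independent copies of $t_{n_j}$, and the $K_j$ are as in \eqref{schur}. We allow $n_j=0$ for $1<j<J$, with $t_0=1$. In particular $\|t_n\|\le C$ and $\|t_n^{-1}\|\le C^n$.

Now let $X_0,\dots,X_J\subset Q$ have $k$ elements each. Let $\cW$ consist of the sites of the $j$-th wall outside $X_j$, for $1\le j<J$; the $X_j$ are the holes in the walls. If $\tilde t$ is the transmission matrix of $\Lambda_n\setminus\cW$, the same computation involves only $k\times k$ matrices and gives
\begin{equation}\label{holes}
|\det\tilde t[X_0,X_J]|\ge C^{-kJ}\prod_{j=1}^J|\det t^{(j)}[X_{j-1},X_j]| .
\end{equation}

By Jacobi's identity, $D_n\det t_n[X_0,X_J]$ is, up to sign, a minor of $H_{\Lambda_n}-z$. It is therefore multi-affine in $V$, that is, of degree at most one in each variable. Its coefficient of $\prod_{x\in\cW}V_x$ is the corresponding minor for $\Lambda_n\setminus\cW$. Lemma~\ref{L:poly}(i), \eqref{schur} and \eqref{holes} yield the gluing inequality
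\begin{equation}\label{glue}
\E\log|\det t_n[X_0,X_J]|\ge\sum_{j=1}^J\E\log|\det t_{n_j}[X_{j-1},X_j]|-CJq .
\end{equation}

Set
\[
a_k(n)=\E\log\|\wedge^kt_n\|,\qquad b_k(n)=\max_{|X|=|Y|=k}\E\log|\det t_n[X,Y]| ,
\]
and
\begin{equation}\label{hM}
h_M=\frac1q\max_{0\le k\le q}(kg+\kappa_k)=\int(g-\lambda)_+\,d\nu_{z,M}(\lambda).
\end{equation}

\begin{lemma}\label{L:bar}
The limits $\kappa_k$ exist, and for $n\ge4$:
\begin{enumerate}[(i)]
\item $(n+1)\kappa_k\le a_k(n)+Ck$;
\item $|b_k(n)-n\kappa_k|\le Cq\sqrt n$, and $\E\log|\det t_n[Y,Y]|\ge n\kappa_k-Cq\sqrt n$ for some $Y$ with $|Y|=k$;
\item $\E\,\Phi(e^{gn}t_n)\le nq\,h_M+Cq\sqrt n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{fact}, $a_k(n+n'+1)\le a_k(n)+a_k(n')+Ck$. This gives the limit and (i). Also $|\kappa_k|\le Cq$.

Let $\xi_{X,Y}$ be $\log|\det t_n[X,Y]|$ minus its mean. A minor of $t_n$ is a quotient of multi-affine polynomials, so Lemma~\ref{L:poly}(iii) gives
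\begin{equation}\label{mgf}
\E e^{s\xi_{X,Y}}\le e^{Cs^2nq}\qquad(|s|\le\tfrac14).
\end{equation}
There are at most $4^q$ minors. Taking $s=\frac14n^{-1/2}$, we get $\E\max\xi_{X,Y}\le Cq\sqrt n$. Since $\|\wedge^kt_n\|$ is at most $2^q$ times the largest $k\times k$ minor,
\[
a_k(n)\le b_k(n)+Cq\sqrt n,\qquad\E\Phi(e^{gn}t_n)\le\max_k\big(kgn+b_k(n)\big)+Cq\sqrt n .
\]
By reflection, $t_n$ and its transpose have the same law. Apply \eqref{glue} to the sequence $Y,X,Y,X,\dots$, where $(Y,X)$ attains $b_k(n)$, and let $J\to\infty$. This gives $b_k(n)\le(n+1)\kappa_k+Cq$, and proves (iii) and the first part of (ii). For the second part use \eqref{glue} with $Y,X,Y$ if $n$ is odd, and with $Y,X,X,Y$ and a middle block of length zero if $n$ is even.
\end{proof}

\subsection{Comparison of the torus with bars}

Let $p_0(z)=\int\log|E-z|\,d\mu_0(E)$. It is the limit of $|\Lambda|^{-1}\E\log|\det(H_\Lambda-z)|$ along cubes.

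\begin{proposition}\label{P:torus}
For every $M$, the upper and lower limits of $L^{-d}\,\E\log|\det(H_{g,L}-z)|$ as $L\to\infty$ are within $CM^{-1/3}$ of $p_0(z)+h_M$.
\end{proposition}

\begin{proof}
Off the layer $x_1=0$, conjugation by $e^{gx_1}$ removes the field. The Schur complement on this layer gives
\begin{equation}\label{ring}
\det(H_{g,L}-z)=D\,\det\big(A-e^{gL}t\big),\qquad\|A\|\le C .
\end{equation}
Here $D$ and $t$ are the determinant and the transmission matrix of the self-adjoint operator on the remaining $L-1$ layers, and $A$ includes the term $-e^{-gL}t^{\mathsf T}$. The formula holds for any cross-section. If the layer $x_1=0$ is reduced to a subset $Y$, it holds with $t[Y,Y]$ in place of $t$.

\emph{Upper bound.} By \eqref{ring},
\[
\log|\det(H_{g,L}-z)|\le\log|D|+\Phi(e^{gL}t)+CL^{d-1},
\]
and $L^{-d}\E\log|D|\to p_0(z)$. We have $\Phi(AA')\le\Phi(A)+\Phi(A')$. Using \eqref{fact} with blocks of length $n$, we get
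\[
\E\Phi(e^{gL}t)\le\tfrac Ln\,\E\Phi(e^{gn}t')+CL^{d-1}\big(\tfrac Ln+n\big),
\]
where $t'$ is the transmission matrix of one block. Cut the cross-section into $\lfloor L/M\rfloor^{d-1}$ copies of $Q$ and a remainder. Then $t'$ differs from a direct sum of copies of $t_n$ and a zero block by a matrix of rank at most $CnL^{d-1}(1/M+M/L)$. By interlacing of singular values, each unit of rank changes $\Phi(e^{gn}t')$ by at most $Cn$. By Lemma~\ref{L:bar}(iii), the upper limit is at most
\[
p_0(z)+h_M+C(n^{-1/2}+n/M).
\]
Take $n=\lceil M^{2/3}\rceil$.

\emph{Lower bound.} Delete $(C/M+o(1))L^d$ sites, so that the torus falls into disconnected rings $(\Z/L\Z)\times Q$. Let $k$ be the smallest maximizer in \eqref{hM}. In each ring reduce the layer $x_1=0$ to the set $Y$ given by Lemma~\ref{L:bar}(ii) for $n=L-1$. By Lemma~\ref{L:poly}(i), these deletions cost at most $(C/M+o(1))L^d$ in the expected logarithm.

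Each ring now has determinant $D_{L-1}\det(A-A')$, with $A'=e^{gL}t_{L-1}[Y,Y]$. By \eqref{schur}, the factors $D_{L-1}$ together contribute $L^d(p_0(z)+O(1/M)+o(1))$. By Lemma~\ref{L:bar}(ii) and \eqref{mgf}, with probability tending to one,
\[
\log|\det A'|\ge L(kg+\kappa_k)-o(L),\qquad\log\|\wedge^jA'\|\le L(jg+\kappa_j)+o(L)\quad(j<k).
\]
We also have $|\det(A-A')|\ge|\det A'|-C^k\max_{j<k}\|\wedge^jA'\|$. By the choice of $k$ the first term dominates. So $\log|\det(A-A')|\ge Lq\,h_M-o(L)$ with probability tending to one. The left side has variance $O(L)$ by Lemma~\ref{L:poly}(iii), so the same bound holds for its mean. Summing over the rings completes the proof.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{T:limit}}

By Proposition~\ref{P:torus}, $L^{-d}\E\log|\det(H_{g,L}-z)|$ converges to a limit $p_g(z)$, and
\begin{equation}\label{rate}
|p_g(z)-p_0(z)-h_M|\le CM^{-1/3}.
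\end{equation}
The measures $\nu_{z,M}$ are supported in $[0,C]$, and \eqref{hM} converges for every $g\ge0$. Hence they converge weakly. Since $|\det t_n|=1/|D_n|$, \eqref{schur} gives $\int\lambda\,d\nu_{z,M}=-\kappa_q/q=p_0(z)+O(1/M)$; this is the Thouless formula for bars \cite{CS}. Adding this to \eqref{hM} proves \eqref{thouless}.

By Lemma~\ref{L:poly}(ii), the functions $L^{-d}\E\log|\det(H_{g,L}-z)|$ are uniformly H\"older continuous in $z\in\C$. So $p_g$ extends to a continuous subharmonic function on $\C$. By Lemma~\ref{L:poly}(iii), the potential of $\mu_{g,L}$ at $z$ has variance at most $CL^{-d}$, which is summable. By the Borel--Cantelli lemma and Fubini's theorem, almost surely these potentials converge to $p_g$ at almost every $z$. The measures $\mu_{g,L}$ are supported in a fixed disc. Thus every weak limit point has potential $p_g$, which determines it. \qed

\section{Extracting the threshold from the decay of the Green function}\label{S:thr}

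We write $\gamma=\gamma(z)$. The symbol $O(n^{-\infty})$ denotes a quantity that decays faster than every power of $n$.

\subsection{One channel}

Let $\tau_n$ be the transmission matrix of the infinite slab $\{1,\dots,n\}\times\Z^{d-1}$.

\begin{lemma}\label{L:one}
Uniformly in $x$ and $y$,
\[
\P\big\{|\tau_n(x,y)|>e^{-\gamma n+n^{4/5}}\big\}=O(n^{-\infty}).
\]
For large $n$ there is $y_n$ with $|y_n|\le Cn$ and $\E\log|\tau_n(0,y_n)|\ge-\gamma n-n^{4/5}$.
\end{lemma}

\begin{proof}
Let $\alpha_n=\max_{y_1=n}\E\log|G(0,y)|$ and $\beta_n=\max_y\E\log|\tau_n(0,y)|$. Both are at least $-Cn$ by Lemma~\ref{L:lip}. By \eqref{CT}, entries whose arguments are more than $C'n$ apart are surely smaller than $e^{-Cn}$. So the maxima are attained within distance $C'n$. Moreover, by Lemma~\ref{L:conc}, any given entry exceeds $e^{\alpha_n+n^{3/4}}$, respectively $e^{\beta_n+n^{3/4}}$, with probability $O(n^{-\infty})$.

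As in \eqref{fact}, $\tau_{2n+1}=\tau_nK\tau_n'$, where $\tau_n'$ is a copy of $\tau_n$. Similarly, the block of $G$ between the hyperplanes $x_1=0$ and $x_1=n+1$ equals $K'\tau_nK''$. By the Schur complement formula and \eqref{CT}, the matrices $K,K',K''$ and their inverses have exponentially decaying entries. In an entry $(0,y)$ of these products with $|y|\le Cn$, indices larger than $n^2$ contribute $O(e^{-cn^2})$. A union bound over the remaining indices gives
\[
\beta_{2n+1}\le2\beta_n+Cn^{3/4},\qquad|\beta_n-\alpha_{n+1}|\le Cn^{3/4}.
\]
By Proposition~\ref{P:gamma}, $\alpha_n\le-\gamma n+C$ and $\alpha_n/n\to-\gamma$. Hence $\beta_n\le-\gamma n+Cn^{3/4}$ and $\beta_n/n\to-\gamma$. Iterating the first inequality now gives $\beta_n\ge-\gamma n-Cn^{3/4}$.
\end{proof}

\subsection{A positive density of channels}

\begin{proof}[Proof of Theorem~\ref{T:thr}]
By \eqref{thouless}, $p_g-p_0=\int(g-\lambda)_+\,d\nu_z$. It suffices to show that this vanishes for $g<\gamma$ and is positive for $g>\gamma$. Let $n$ be large and $M=n^{6d}$.

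The matrices $t_n$ and $\tau_n[Q,Q]$ differ by a matrix of rank at most $CnM^{d-2}$. Lemma~\ref{L:one} and interlacing give, for all $k$,
\begin{equation}\label{ak}
a_k(n)\le k\big(-\gamma n+2n^{4/5}\big)+Cn^2M^{d-2}.
\end{equation}
If $g<\gamma$, Lemma~\ref{L:bar}(i) yields $h_M\le Cn/M$, and \eqref{rate} gives $p_g(z)=p_0(z)$. From now on let $g>\gamma$.

\emph{One block.} Let $X$ be the set of points of $n^2\Z^{d-1}\cap Q$ at distance at least $2n^2$ from the complement of $Q$. Put $X'=X+y_n$ and $k=|X|$. Then $k\ge cq\,n^{-2(d-1)}\ge n^2M^{d-2}$.

By \eqref{CT}, $t_n[X,X']$ differs from the diagonal matrix with entries $\tau_n(x,x+y_n)$ by $O(e^{-cn^2})$ in norm. By Lemma~\ref{L:lip}, all these entries exceed $e^{-n^{3/2}}$ in modulus outside an event of probability $O(n^{-\infty})$. Off that event,
\[
\log|\det t_n[X,X']|\ge\sum_{x\in X}\log|\tau_n(x,x+y_n)|-1 .
\]
The left side has polynomially bounded variance by \eqref{mgf}, and a polynomially bounded median by the last inequality. So both sides have polynomially bounded second moments, and the exceptional event is negligible in the mean. By Lemma~\ref{L:one},
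\begin{equation}\label{oneblock}
\E\log|\det t_n[X,X']|\ge k\big(-\gamma n-2n^{4/5}\big).
\end{equation}

\emph{Many blocks.} The error $Cq$ per wall in \eqref{glue} is much larger than $kn$, so \eqref{glue} is of no use here. Instead we remove the walls analytically. Take $J$ blocks of length $n$, with holes $X_0,X_1,\ldots=X,X',X,X',\dots$, and let $\cW$ be the set of wall sites outside the holes. Let $t(\zeta)$ be the transmission matrix of the whole bar for the potential $V+\zeta1_\cW$, and put
\[
\phi(\zeta)=\E\log|\det t(\zeta)[X_0,X_J]| .
\]
If $\operatorname{Im}\zeta<\eta/2$, the resolvent of this operator, and of its restriction to any subset, is bounded by $2/\eta$. By the Schur complement formula it is also uniformly bounded for $|\zeta|>C_0$, if $C_0$ is large. As $\zeta\to\infty$ it converges to the resolvent with $\cW$ deleted. Thus $\phi$ is subharmonic on
\[
\Omega=\{\operatorname{Im}\zeta<\eta/2\}\cup\{|\zeta|>C_0\}\cup\{\infty\},
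\]
a simply connected domain that does not depend on $n$ or $J$.

The factorization \eqref{fact} holds on $\Omega$, with the same $t^{(j)}$ and with $\|K_j(\zeta)\|\le C$. By \eqref{ak},
\[
\phi\le S:=Jk\big(-\gamma n+Cn^{4/5}\big)\quad\text{on }\Omega .
\]
By \eqref{holes} and \eqref{oneblock}, $\phi(\infty)\ge S-CJkn^{4/5}$. Map $\Omega$ conformally onto the unit disc, sending $0$ to $0$, and apply the three circles theorem to $\phi-S\le0$. For small $\delta$ we get
\[
\max_{|\zeta|\le\delta}\phi(\zeta)\ge S-C\log(1/\delta)\,Jkn^{4/5}.
\]
On the other hand, Lemma~\ref{L:poly}(ii), applied to the numerator and the denominator of the minor, gives $|\phi(\zeta)-\phi(0)|\le CJq\,|\zeta|^{1/2}$. Choose $\delta=(k/q)^2$, so that $\log(1/\delta)\le C\log n$. Then
\[
a_k\big(J(n+1)-1\big)\ge\phi(0)\ge-Jk\big(\gamma n+Cn^{4/5}\log n\big).
\]
Letting $J\to\infty$, we obtain $\kappa_k\ge-k(\gamma+Cn^{-1/5}\log n)$. For large $n$ it follows that $h_M\ge c(g-\gamma)n^{-2d+2}$. The error in \eqref{rate} is only $Cn^{-2d}$. Hence $p_g(z)>p_0(z)$.
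\end{proof}

\subsection{The characterization}

\begin{proof}[Proof of Corollary~\ref{C:curve}]
The function $h=p_g-p_0$ is continuous and nonnegative. By Theorem~\ref{T:thr}, $\cU_g=\{h>0\}\setminus\R$, which is open. It is bounded because $\gamma(z)\to\infty$ as $|z|\to\infty$, by the Neumann series. Outside $\overline{\cU_g}$ we have $h=0$, so $\mu_g=\mu_0$ there.

Let $z\in\partial\cU_g\setminus\R$, so that $h(z)=0$. If $z\notin\supp\mu_g$, then $h$ is harmonic near $z$. It therefore vanishes near $z$, a contradiction. Finally, $\cU_g$ is empty for $g\le g_c$. For $g>g_c$ it is nonempty, open and bounded, and so has a non-real boundary point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:char}]
If $E\in\Sloc$, then $\gamma$ is bounded below near $E$, and Corollary~\ref{C:curve} gives (ii). Clearly (ii) implies (iii).

Assume (iii). Let $U_+$ be the upper half of $U$, and pick $z_0\in U_+$. Choose $g\in(0,\gamma(z_0)]$ with $\mu_g(U\setminus\R)=0$. Then $p_g-p_0$ is harmonic and nonnegative on $U_+$. By Theorem~\ref{T:thr} it vanishes at $z_0$, hence on all of $U_+$. By Theorem~\ref{T:thr} again, $\gamma\ge g$ on $U_+$. Theorem~\ref{T:conv} gives (i).

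If $g_c>0$, then $\Sloc=\R$ by Theorem~\ref{T:conv}. Conversely, if $\Sloc=\R$, then $\gamma$ is bounded below near every real point. It is also bounded below near every non-real point by \eqref{CT}, and it tends to infinity with $|z|$. By compactness, $g_c>0$.
\end{proof}

\appendix

\section{Multi-affine polynomials of the potential}

\begin{lemma}\label{L:poly}
Let $P\ne0$ be a multi-affine polynomial in $\{V_x\}_{x\in\Lambda}$ with complex coefficients, and let $\cW\subset\Lambda$. With $C$ depending only on $\rho$:
\begin{enumerate}[(i)]
\item If $P_\cW$ is the coefficient of $\prod_{x\in\cW}V_x$, then $\E\log|P|\ge\E\log|P_\cW|-C|\cW|$. Also $\E|P|^{-1/2}\le C^{|\Lambda|}|P_\Lambda|^{-1/2}$.
\item $\big|\E\log|P(V+\zeta1_\cW)|-\E\log|P(V)|\big|\le C|\cW|\,|\zeta|^{1/2}$ for $\zeta\in\C$.
\item $\E\exp\big(s(\log|P|-\E\log|P|)\big)\le e^{Cs^2|\Lambda|}$ for $|s|\le\frac12$, and $\Var\log|P|\le C|\Lambda|$.
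\end{enumerate}
\end{lemma}

\begin{proof}
As a function of one variable $v$, $P$ is either constant or of the form $a(v-w)$. Uniformly in $w\in\C$ we have $\E|v-w|^{-1/2}\le C$, and hence $\E\log|v-w|\ge-C$. This gives (i), one variable at a time. Part (ii) follows in the same way from
\[
\big|\log|u|-\log|u'|\big|\le C|u-u'|^{1/2}\big(|u|^{-1/2}+|u'|^{-1/2}\big).
\]
The centered variable $\xi=\log|v-w|-\E\log|v-w|$ satisfies $\E e^{3|\xi|/4}\le C$ uniformly in $w$. So $\E e^{s\xi}\le e^{Cs^2}$ for $|s|\le\frac12$. By Jensen's inequality, the same bound holds conditionally for each martingale difference of $\log|P|$. This proves (iii).
\end{proof}

\section{Estimates for the Green function}\label{A:G}

We use two standard bounds, valid for all $\Lambda\subset\Z^d$ and non-real $z$. They are the Combes--Thomas estimate (e.g., \cite[Appendix~B]{KNR}) and the a priori bound of \cite{AM} (see \cite[Lemma~2.1]{ASFH}):
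\begin{equation}\label{CT}
|G_\Lambda(x,y)|\le\tfrac2\eta\,e^{-c\min\{\eta,1\}|x-y|},\qquad\E|G_\Lambda(x,y)|^{1/2}\le C .
\end{equation}

\begin{lemma}\label{L:tri}
For $x,y,w\in\Lambda$ and $u\ge0$ we have $\P\{\Theta_\Lambda(x,y,w)>u\}\le8\|\rho\|_\infty e^{-u}$.
\end{lemma}

\begin{proof}
By the Schur complement formula at $y$,
\[
G_\Lambda(x,y)=\frac{a}{\zeta},\qquad G_\Lambda(y,w)=\frac{a'}{\zeta},\qquad G_\Lambda(x,w)=a''+\frac{aa'}{\zeta},\qquad\zeta=V_y-\varsigma,
\]
where $a,a',a'',\varsigma$ do not depend on $V_y$. We may assume $aa'\ne0$. With $b=a''/(aa')$,
\[
\frac{G_\Lambda(x,w)}{G_\Lambda(x,y)G_\Lambda(y,w)}=\zeta(1+b\zeta).
\]
Either $|1+b\zeta|\ge\frac12$ or $|b\zeta|\ge\frac12$. So the modulus of this ratio is at least $\frac12\min\{|\zeta|,|\zeta+1/b|\}$. If it is smaller than $e^{-u}$, then $V_y$ lies within $2e^{-u}$ of one of two given points.
\end{proof}

\begin{lemma}\label{L:lip}
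Let $\Lambda$ be $\Z^d$ or a slab. Uniformly for non-real $z$ in a bounded set,
\[
\P\{T_\Lambda(x,y)>u(1+|x-y|)\}\le Ce^{-cu}.
\]
Moreover, for $\ell\ge1$,
\begin{equation}\label{chain}
\big\|\max_{|x|\le\ell}T(0,x)\big\|_{L^{4d}(\P)}\le C\ell .
\end{equation}
\end{lemma}

\begin{proof}
First let $x,y$ be neighbors, and let $S$ consist of $x$, $y$ and their neighbors in $\Lambda$. Then $G_\Lambda[S,S]^{-1}=H_S-z-\Sigma$. The matrix $\Sigma$ is independent of $V|_S$ and vanishes in the rows and columns $x,y$. Its entries are sums of boundedly many entries of $G_{\Lambda\setminus S}$. By Cramer's rule, $G_\Lambda(x,y)=P/\det(H_S-z-\Sigma)$, where $P$ is multi-affine in $V|_{S\setminus\{x,y\}}$ with top coefficient $\pm1$. By Lemma~\ref{L:poly}(i) and \eqref{CT}, both $1/|P|$ and the determinant have a bounded moment of some positive order. Hence $T_\Lambda(x,y)$ has an exponential tail.

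For general $x,y$, apply \eqref{tri} along a path. This bounds $T_\Lambda(x,y)$ by a sum of at most $C(1+|x-y|)$ variables with uniformly exponential tails. H\"older's inequality gives the first claim.

For \eqref{chain}, let $x^{(j)}$ be $x$ with its coordinates rounded toward zero to multiples of $2^j$. By \eqref{tri},
\[
T(0,x)\le T(0,0)+\sum_{2^j\le\ell}\Big(T(x^{(j+1)},x^{(j)})+\Theta(0,x^{(j+1)},x^{(j)})\Big).
\]
The $j$-th term is determined by $x^{(j)}$, which takes at most $(3\ell2^{-j})^d$ values. For each value its $L^{4d}$ norm is at most $C2^j$. So the left side of \eqref{chain} is at most $C\sum_{2^j\le\ell}(\ell2^{-j})^{1/4}2^j\le C\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gamma}]
Let $a(x)=\E T(0,x)$. It is finite by Lemma~\ref{L:lip}, and differs from $-\E\log|G(0,x)|$ by at most $C$, by \eqref{CT}. By \eqref{tri} and Lemma~\ref{L:tri}, $a(x+y)\le a(x)+a(y)+C$. Thus $\gamma(z)$ exists and $a(ne_1)\ge\gamma(z)n-C$. Positivity follows from \eqref{CT}. The function $a$ is invariant under the symmetries of the cube, and $2|x|e_1$ is a sum of two images of $x$ under these symmetries. Hence $2a(x)\ge2\gamma(z)|x|-C$.
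\end{proof}

\section{A concentration estimate}

We use \cite[Theorem~6.7]{BLM} in the following form. Let $Z$ be a function of finitely many independent variables, and let $Z_i$ be its supremum over the $i$-th variable. If $\sum_i(Z_i-Z)^2\le v$ surely, then $\P\{Z<\E Z-u\}\le e^{-u^2/2v}$.

\begin{lemma}\label{L:conc}
Fix a non-real $z$ and $C'>0$, and let $\Lambda$ be $\Z^d$ or a slab. Uniformly for $x,y\in\Lambda$ with $|x-y|\le C'n$,
\[
\P\big\{\log|G_\Lambda(x,y)|>\E\log|G_\Lambda(x,y)|+n^{3/4}\big\}=O(n^{-\infty}).
\]
\end{lemma}

\begin{proof}
Write $T=T_\Lambda$; it differs from $-\log|G_\Lambda|$ by at most $C$. Put
\[
\ell=\lceil n^{1/3}\rceil,\qquad b=\log^2n,\qquad r=\ell b^2,\qquad J=\lceil nb^2/\ell\rceil .
\]
For $u,v\in\Lambda$ with $|u-v|\le\ell+1$, give the link $(u,v)$ the weight
\[
w(u,v)=\min\{T_{\Lambda\cap B_r(u)}(u,v),\ \ell b\}+2b .
\]
Let $Z$ be the least total weight of a chain from $x$ to $y$ with at most $J$ links.

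\emph{Comparison of $Z$ with $T$.} By Lemmas~\ref{L:tri} and~\ref{L:lip}, outside an event of probability $O(n^{-\infty})$ we have $T(u,v)\le\frac b2(1+|u-v|)$ and $\Theta_\Lambda\le b$ throughout $\Lambda\cap B_{n^2}(x)$. Assume these bounds. The geometric resolvent identity and \eqref{CT} give $|w-2b-T|\le1$ on every link. Hence $T(x,y)\le Z$ by \eqref{tri}.

Conversely, suppose $|u-y|>\ell+1$, and let $\chi=1_{B_\ell(u)}$. The identity $[\chi,G_\Lambda]=G_\Lambda[H_\Lambda,\chi]G_\Lambda$ provides neighbors $v,v'$, at distance $\ell$ or $\ell+1$ from $u$, such that
\[
T(u,y)\ge T(u,v)+T(v',y)-b .
\]
Then $w(u,v')\le T(u,y)-T(v',y)+6b$, and $T(u,y)-T(v',y)\ge c\ell$ by \eqref{CT}. Starting at $x$ and repeating this step, we come within $\ell+1$ of $y$ after at most $Cnb/\ell<J$ steps. So $Z\le T(x,y)+6bJ$. Since $Z\le n^2$ and $\|T(x,y)\|_2\le Cn$, it also follows that $|\E Z-\E T(x,y)|\le7bJ=o(n^{3/4})$.

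\emph{Concentration of $Z$.} Group the potentials into cubes of side $\lceil r\rceil$, and fix an optimal chain. Changing one cube can increase $Z$ only if the chain has a point within distance $r$ of it. There are at most $CJ$ such cubes. For each of them, replace the part of the chain between the first and the last such point by a chain with the fewest possible links. This does not increase the number of links, and shows that $Z$ increases by at most $Crb$. We may therefore take $v=CJr^2b^2\le Cn^{4/3}b^8$, and $u=n^{3/4}/2$.
\end{proof}

\end{document}
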